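\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\PP{\mathbb{P}}

\title{Algebraic Embeddings of $\CC^d$ into $\SL_n(\CC)$: the Sharp Bound for Large $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $b=n(n+1)/2-1$ be the dimension of a Borel subgroup of $\SL_n(\CC)$. For $n\ge 300$ and $d<b$, we show that the algebraic automorphisms of $\SL_n(\CC)$ act transitively on the algebraic embeddings $\CC^d\to\SL_n(\CC)$. The bound on $d$ is optimal: transitivity fails for $d=b$ and every $n\ge 8$.
\end{abstract}

\maketitle

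\section{Introduction}

By an embedding we mean a closed algebraic embedding. Two morphisms into a variety are \emph{equivalent}, written $f\sim g$, if they differ by an algebraic automorphism of that variety. By a theorem of Nori, Srinivas \cite{Sr} and Kaliman \cite{Ka1}, all embeddings of a smooth affine variety of dimension $d$ into $\CC^N$ are equivalent when $2d+2\le N$.

For the target $\SL_n$ with $n\ge3$, Stampfli \cite{St} showed that all embeddings of the line are equivalent. Feller and van Santen \cite{FvS} extended this to almost all connected linear algebraic groups. Kaliman \cite[Theorem~0.5]{Ka2} extended it to embeddings $\CC^d\to\SL_n$ with $d\le n/3-1$. In the other direction, Blanc and van Santen \cite{BvS} found non-equivalent embeddings of $\CC^2$ as hypersurfaces of $\SL_2$.

We determine, for all large $n$, the first dimension in which uniqueness fails. Throughout,
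\[
b=\frac{n(n+1)}2-1 .
\]

\begin{maintheorem*}[see Theorems~\ref{thm.unique} and~\ref{thm.sharp}]
If $n\ge300$ and $d<b$, then all embeddings $\CC^d\to\SL_n$ are equivalent. If $n\ge 8$, then there are two non-equivalent embeddings $\CC^b\to\SL_n$.
\end{maintheorem*}

As $2b=\dim\SL_n+n-1$, the first statement goes about $n/2$ dimensions beyond the range $2d+2\le\dim\SL_n$ suggested by affine space. In these dimensions one cannot remove the double points of a projection by general position. The hypothesis $n\ge300$ comes from rough dimension counts, and we do not know whether the first statement holds for all $n\ge3$. Nothing is claimed about $\SL_2$.

As in \cite{St}, we project to some columns and modify the others. As in \cite{Ka2}, generic projections come from the transversality theorem of \cite{AFKKZ}. Rapidly growing exponents are used as in Nagata's proof of Noether normalization. Our treatment of double points is inspired by Zeeman's unknotting argument \cite{Ze} and by Quillen's patching \cite{Qu}. The example in dimension $b$ is built from Cohn's matrix \cite{Co}.

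\section{Automorphisms of $\SL_n$ and standard embeddings}

We write $\pi_j$ for the projection to the first $j$ columns and $E_{ij}(q)$ for an elementary matrix. Let $B\subseteq\{1,\dots,n\}$, and let $Z$ be a matrix with columns indexed by $B$ and rows indexed by the complement of $B$. Then $h_B(Z)\in\SL_n$ is the identity matrix with the block $Z$ inserted. We put $h_j=h_{\{j\}}$. The maps
\[
X\longmapsto X\cdot h_B(Z(X))\qquad\text{and}\qquad X\longmapsto E_{ij}(q(X))\cdot X
\]
are automorphisms of $\SL_n$ if $Z$ is polynomial in the columns outside $B$ and $q$ is polynomial in the rows other than the $i$-th, cf.\ \cite[Lemma~1]{St}. Define
\[
w\colon(\CC^{n-1})^n\longrightarrow\SL_n,\qquad w(z_1,\dots,z_n)=h_1(z_1)\cdots h_n(z_n).
\]
Omitted trailing arguments of $w$ are zero.

A map between affine spaces is \emph{straight} if it is a linear injection followed by a tame automorphism. Compositions of straight maps are straight. An embedding $\CC^m\to\SL_n$ is \emph{standard} if it is equivalent to $w\circ\kappa$ with $\kappa$ straight.

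\begin{lemma}\label{lem.standard}
The map $w$ is an isomorphism onto the set of matrices with all leading principal minors equal to $1$, and $z_1,\dots,z_j$ are polynomials in $\pi_j w(z)$. For $m<n(n-1)$, all standard embeddings of $\CC^m$ are equivalent.
\end{lemma}

\begin{proof}
Let $X^{(j)}$ arise from $X$ by replacing the last $n-j$ columns with those of the identity. If $X=w(z)$, then $X^{(j)}=h_1(z_1)\cdots h_j(z_j)$ has determinant $1$. Conversely, if all $X^{(j)}$ have determinant $1$, then $(X^{(j-1)})^{-1}X^{(j)}$ has the form $h_j(z_j)$. This proves the first sentence.

Two straight maps $\CC^m\to\CC^{n(n-1)}$ differ by a tame automorphism. Using a spare coordinate, we may take it of Jacobian $1$. It is then a product of elementary automorphisms $\exp\delta$. Let $\Delta$ be the product of the leading principal minors. Every matrix with $\Delta\neq0$ is uniquely a diagonal matrix times some $w(z)$. So $\delta$ defines a locally nilpotent derivation of $\CC[\SL_n]_\Delta$ that kills $\Delta$. For large $l$, the derivation $\Delta^l\delta$ preserves $\CC[\SL_n]$, and $\exp(\Delta^l\delta)$ extends $\exp\delta$.
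\end{proof}

\section{Finite and generic projections}

A \emph{place} of an irreducible affine variety $W$ is a non-archimedean absolute value on $\CC(W)$, trivial on $\CC$, that exceeds $1$ on some regular function. For a tuple $\varphi$ of functions, $|\varphi|$ is the largest absolute value of an entry, and $\varphi$ is \emph{bounded} if $|\varphi|\le1$. By the valuative criterion, a morphism $\varphi\colon W\to\CC^l$ is finite if and only if it is unbounded at every place. In that case, integral equations give for each $\psi\in\CC[W]$ a constant $c$ with $|\psi|\le|\varphi|^c$ at all places. A morphism to $\SL_n$ is \emph{finite over} a set of columns if its projection to these columns is finite.

If $|\varphi|>1$, the place has a centre in the part at infinity of $\overline{\varphi(W)}\subseteq\PP^l$. This part has dimension less than $\dim W$. A linear form $\lambda$ in the entries of $\varphi$ is \emph{large} if $|\lambda(\varphi)|=|\varphi|$, that is, if it does not vanish identically on the centre. Whenever we choose generic linear forms, we take them with rational coefficients. Powers of tuples are taken entrywise.

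A \emph{pair} in $W$ is a subscheme of length two. A morphism $\varphi$ \emph{contracts} a subscheme if it is constant on it. We write $D(\varphi)$ for the set of points that lie in a contracted pair. A finite morphism is an embedding if and only if $D(\varphi)=\varnothing$.

Let $\varphi\colon W\to\CC^l$ be finite. Its \emph{conductor} is the largest ideal of $\CC[W]$ contained in the algebra generated by the entries of $\varphi$. The corresponding \emph{conductor scheme} has support $D(\varphi)$. It contains every contracted pair as a subscheme, because an ideal of constant functions on a pair is zero.

We also use the usual projection lemma: if all tangent spaces of a closed subscheme of $\CC^l$ have dimension less than $e/2$, then a generic linear map to $\CC^e$ embeds it.

\medskip
The next proposition is where the exact value of $b$ enters.

\begin{prop}\label{prop.finite}
Let $n\ge8$ and $d<b$, and let $f\colon\CC^d\to\SL_n$ be an embedding. There is an automorphism $\varphi$ of $\SL_n$, defined over $\QQ$, such that $\varphi f$ is finite over the columns $3,\dots,n$.
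\end{prop}

\begin{proof}
Let $\mu=\lfloor n/2\rfloor$ and $\omega(X)=X(e_1\wedge\dots\wedge e_\mu)$. List first the groups $E_{j+1,j}$ with $j\ne\mu$, and then the groups $E_{ij}$ with $i<j$, in order of increasing $j-i$. This gives $b-1$ one-parameter groups $u_1,\dots,u_{b-1}$, all of which fix $e_1\wedge\dots\wedge e_\mu$. Put
\[
\xi_\nu=\begin{cases}e_1\wedge\dots\wedge e_j&\text{if }u_\nu=E_{j+1,j},\\ e_1\wedge\dots\wedge e_{i-1}\wedge e_j&\text{if }u_\nu=E_{ij},\ i<j.\end{cases}
\]
Then $u_\nu(z)\xi_\nu=\xi_\nu+z\xi'_\nu$ with $\xi'_\nu\neq0$, and all later groups in the list fix $\xi_\nu$. Choose generic linear forms $\ell_\nu$ and integers $1\ll M_1\ll\dots\ll M_{b-1}$. Then
\[
\varphi_1(X)=X\cdot\bigl(u_1(\ell_1(\omega)^{M_1})\cdots u_{b-1}(\ell_{b-1}(\omega)^{M_{b-1}})\bigr)^{-1}
\]
is an automorphism that preserves $\omega$. Let $g=\varphi_1f$. We claim that there is no place of $\CC^d$ with
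\begin{equation}\label{eq.control}
|\omega|>1\qquad\text{and}\qquad |g|\le|\omega|^4 .
\end{equation}

Take a smooth projective model of $\CC^d$ on which $[1:\omega]$ is a morphism, and on which the zeros and poles of all non-zero minors of $f$ lie in a simple normal crossing divisor. Suppose that a place satisfies \eqref{eq.control} and that its centre is contained in exactly $s$ components of this divisor. At the generic point of the centre, each non-zero minor $F$ of $f$ is a unit times a monomial in $s$ local equations. So any $s+1$ of the numbers $\log|F|$ satisfy a non-trivial integral linear relation, with coefficients bounded in terms of $f$ alone.

The $s$ components meet in dimension $d-s$. As the $\ell_\nu$ are generic, at most $d-s\le b-1-s$ of them vanish on the centre. Thus at least $s$ of them are large. We have
\[
f\xi_\nu=g\,u_1\cdots u_{\nu-1}\bigl(\xi_\nu+\ell_\nu(\omega)^{M_\nu}\xi'_\nu\bigr).
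\]
The minors of $g\,u_1\cdots u_{\nu-1}$ and of its inverse have absolute value at most $|\omega|^{n(4+M_1+\dots+M_{\nu-1})}$. Hence, if $\ell_\nu$ is large, some minor $F_\nu$ of $f$ satisfies
\[
M_\nu/2\le\log|F_\nu|/\log|\omega|\le2M_\nu .
\]
The entries of $\omega$ are minors too. Together with $\log|\omega|$ we obtain $s+1$ numbers that grow too fast to satisfy one of the relations above. This proves the claim.

Since $\mu(n-\mu)\ge2n$, there is an $(n-\mu)\times\mu$ matrix $Z$ whose entries are the cubes of the entries of the last two columns, and zeros. Let $\varphi_2(X)=X\cdot h_{\{1,\dots,\mu\}}(-Z)$ and $g'=\varphi_2g$. Suppose that $\pi_{n-2}g'$ is bounded at a place. Then the last two columns have absolute value $R>1$, and all minors of $g'$ and of its inverse have absolute value at most $R^2$. From $g=g'h_{\{1,\dots,\mu\}}(Z)$ and $|Z|=R^3$ we get $|g|\le R^4$ and $|\omega(g)|\ge R$. This contradicts the claim. So $\pi_{n-2}g'$ is finite, and it remains to permute the columns, up to sign.
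\end{proof}

From now on let $p=\lfloor n/2\rfloor+2$. Note that $p(n-1)\ge b+1$ for $n\ge3$.

\begin{lemma}\label{lem.forms}
Let $g\colon W\to\SL_n$ be finite over the columns $3,\dots,n$, with $\dim W\le p(n-1)$. For $j\le p$, let $\lambda_j$ be a generic $(n-1)$-tuple of linear forms in the columns of index greater than $\max(j,2)$. Then $(\lambda_1(g),\dots,\lambda_p(g))$ is finite.
\end{lemma}

\begin{proof}
Consider the part at infinity of the projection of $g(W)$ to the columns $3,\dots,n$. The stratum on which the last non-zero column is the $i$-th has dimension less than $\min(n(i-2),\dim W)$. The forms in the $\lambda_j$ with $j<i$ are generic members of linear systems without base points on this stratum. Their number is $(n-1)\min(i-1,p)\ge\min(n(i-2),\dim W)$. So they have no common zero there, and some form is large at each place.
\end{proof}

\begin{lemma}\label{lem.generic}
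Let $n\ge3$ and let $f\colon\CC^d\to\SL_n$ be an embedding. There is an automorphism $\alpha$ with the following property. Let $\varphi$ be an automorphism defined over $\QQ$, and let $\pi$ be the projection to some $j<n$ columns, where $3d<2nj$. If $\rho=\pi\varphi\alpha f$ is finite, then its fibres have length at most two, and the tangent spaces of its conductor scheme have dimension at most $2d-nj$.
\end{lemma}

\begin{proof}
Let $S_0$ consist of three copies of $\Spec\CC[y,z]/(y,z)^3$. The group generated by the $\mathbb G_a$-actions on $\SL_n$ realizes any volume preserving jets at finitely many points with distinct images \cite[Theorem~4.14]{AFKKZ}. It is therefore transitive on the variety of embeddings $S_0\to\SL_n$. By \cite[Theorem~1.15]{AFKKZ}, it contains an irreducible algebraic family such that, for any two smooth subvarieties of this variety, a generic translate of one is transversal to the other. The same family works for the variety of embeddings of any $S\subseteq S_0$ of length at most three, since restriction to $S$ is smooth and surjective.

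We apply this to the embeddings of $S$ into $f(\CC^d)$ and to the embeddings contracted by $\pi\varphi$. There are only countably many cases, so one $\alpha$ serves for all of them. If $S$ has length three, the first subvariety has dimension $3d$ and the second has codimension $2nj$. This gives the statement on fibres.

For the conductor we pass to completions. Suppose that a fibre consists of two points $x,x'$. Then $\rho$ is immersive at both, and the two branches are transversal. The equations of the branch through $x'$ pull back to elements of the conductor at $x$, with $nj-d$ independent differentials.

Suppose that a fibre is non-reduced, with support $x$. Choose coordinates $u_1,\dots,u_{d-1},y$ at $x$ and a function $v$, such that the $u_i$ and $v$ come from the target and $v$ is a unit times $y^2$ modulo the $u_i$. The completed local ring is free over $\CC[[u,v]]$ with basis $1,y$. Write $\rho_i=a_i+c_iy$ accordingly. The $c_i$ lie in the conductor, and $\partial_y\rho_i\equiv c_i$ modulo $\partial_yv$. Transversality for $S=\Spec\CC[y]/(y^2)$ says that the images of $d\rho$ and $d(\partial_y\rho)$ span $\CC^{nj}$. So the $\partial_y\rho_i$ have at least $nj-d+1$ independent differentials, and the $c_i$ have at least $nj-d$.
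\end{proof}

\begin{lemma}\label{lem.perturb}
There is a morphism $\Omega\colon\CC^l\to\SL_n$ with $\Omega(0)=1$ and the following property. Let $\zeta\subseteq\CC^m$ be a pair, $g\colon\zeta\to\SL_n$ a morphism, and $\pi\colon\SL_n\to Y$ a smooth morphism to an irreducible variety. The affine linear maps $Q\colon\CC^m\to\CC^l$ for which $\pi(\Omega(Q)g)$ contracts $\zeta$ form a set of codimension at least $\dim Y$.
\end{lemma}

\begin{proof}
Take a product of elementary matrices that is dominant as a function of their entries. Let $\Omega$ be the product of $n^2$ copies of it, in independent variables. It is smooth wherever one copy is smooth, hence outside a set of codimension at least $n^2>\dim Y$. The claim follows because $Q|_\zeta$ is an arbitrary map $\zeta\to\CC^l$.
\end{proof}

\section{Embeddings of $\CC^d$ into $\SL_n$ for $d<b$}

In this section $n\ge300$.

\begin{theorem}\label{thm.unique}
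For $d<b$, all embeddings $\CC^d\to\SL_n$ are equivalent.
\end{theorem}

We will join a given embedding to a standard one through two families of embeddings. The next proposition turns such a family into an equivalence. We write $F_t=F(\cdot,t)$ and $\pi'=\pi_{n-14}$.

\begin{prop}\label{prop.isotopy}
Let $m\le b$, and let $F,F'\colon\CC^m\times\CC\to\SL_n$ be morphisms with $F_0=F_0'$. Assume the following:
\begin{enumerate}[\rm(a)]
\item $F'$ is a standard embedding and $\pi'F'$ is an embedding;
\item every $F_t$ is an embedding;
\item $\pi'F$ is finite with fibres of length at most two, and the tangent spaces of its conductor scheme have dimension less than $m/2$;
\item $\dim D(\pi_{n-1}F)\le3n$.
\end{enumerate}
Then $F_1$ is standard.
\end{prop}

Its proof rests on the following lemma.

\begin{lemma}\label{lem.chain}
Let $W$ be an affine space of dimension at most $b+1$. Let $\tau\in\CC[W]$ and $\Gamma\colon W\times\CC\to\SL_n$ be defined over a finitely generated field $K$. Assume that $\Phi=\Gamma(\cdot,0)$ and $\Phi'=\Gamma(\cdot,\tau^2)$ are finite over the same $n-2$ columns, and put $D=D(\Phi)\cup D(\Phi')$. Let $a$ be an infinite sequence of complex numbers that are algebraically independent over $K$. Then there is a closed subscheme $C\subseteq W$, defined over $K(a)$, such that:
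\begin{enumerate}[\rm(i)]
\item if $\iota$ is an embedding into $W$ and $\tau\circ\iota$ vanishes on the scheme $\iota^{-1}(C)$, then $\Phi\iota\sim\Phi'\iota$;
\item $\dim(C\setminus D)\le2\dim W-(n-6)^2$;
\item $C\cap Y=\varnothing$ for every closed $Y\subseteq W$ of dimension at most $13n$ that is disjoint from $D$ and is defined over a field $K'\supseteq K$ over which $a$ is algebraically independent.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem.chain}]
We may assume that the $n-2$ columns are the last ones. An affine linear map is \emph{fresh} if its coefficients are distinct terms of $a$ that have not been used before. At a place, $R$ denotes the absolute value of the tuple of coordinates of $W$.

\smallskip
\emph{Step 1: the first round.} Choose $\lambda_1,\dots,\lambda_p$ as in Lemma~\ref{lem.forms}, for both $\Phi$ and $\Phi'$. For $j=1,\dots,n$ in turn, apply the automorphism
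\[
X\longmapsto X\cdot h_j\bigl(\lambda_j(X)^{M_j}+\alpha_j(X)\bigr).
\]
Here $\alpha_j$ is a fresh affine linear function of the columns other than the $j$-th, and the first summand is omitted for $j>p$. Let $\varphi$ be the composition, and put $g=\varphi\Phi$ and $g'=\varphi\Phi'$.

The forms $\lambda_j$ involve only columns that have not yet been changed. There is a constant $c$ such that at each place $|\lambda_j(\Phi)|\ge R^{1/c}$ for some $j\le p$. The matrix before the $j$-th change, its inverse and $\alpha_j$ are bounded by a power of $R$ that does not depend on $M_j$. So if $1\ll M_1\ll\dots\ll M_p$, the $j$-th column of $g$ is unbounded. Thus $\pi_pg$ is finite, and likewise $\pi_pg'$.

\smallskip
\emph{Step 2: row operations.} By Suslin's theorem \cite{Su}, $\SL_n$ of a polynomial ring over a field is generated by elementary matrices. The matrix $\varphi(\Gamma(\cdot,t))\cdot g^{-1}$ equals $1$ at $t=0$. It is therefore a product of elementary conjugates of matrices $E_{ij}(tq)$. Now substitute $t=\tau^2$. By a theorem of Tits \cite[Theorem~3]{Ni}, for every ideal $I$, an elementary conjugate of $E_{ij}(q)$ with $q\in I^2$ is a product of matrices $E_{kl}(q')$ with $q'\in I$. We get a finite sequence
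\[
g=g_0,\ g_1,\ \dots,\ g_r=g',\qquad g_{\nu}=E_{i_\nu j_\nu}(\tau q_\nu)\,g_{\nu-1},
\]
defined over the field generated by $K$ and the coefficients used in Step~1.

\smallskip
\emph{Step 3: the second round.} Let $s_1=\lfloor(n-p)/12\rfloor$, $s_2=\lfloor n/60\rfloor+4$ and $\rho=5(n-7)$. As $s_1\ge(n-26)/24$ and $n\ge300$, we have
\begin{equation}\label{eq.count}
s_1\rho\ge6s_2n\qquad\text{and}\qquad(2s_1+s_2)\rho\ge b+1 .
\end{equation}
Choose disjoint blocks of six columns: $s_1$ blocks of type I and $s_1$ of type II among the last $n-p$ columns, and $s_2$ of type III among the first $p$. Let $T$ be the rest of the first $p$ columns. Every column that lies in no block so far becomes a block by itself. Order the blocks as follows: type I, type II, type III, single columns.

To each block $B$ of six columns attach a generic $\rho$-tuple $\lambda_B$ of linear forms. For type I these are forms in $\pi_pg$, for type II in $\pi_pg'$, and for type III in the columns $T$ of $g$. At every place the following holds.
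\begin{itemize}
\item[($*$)] If the columns $T$ of $g$ have absolute value less than $|\pi_pg|$, then a form of type I is large. The same holds for $g'$ and type II. In every case, some form is large.
\end{itemize}
Indeed, in the first two situations the centre lies in a projective space of dimension $6s_2n-1$, and the first inequality in \eqref{eq.count} applies. For the last assertion we may assume that we are not in the first situation. Consider the closure of the image of $(\pi_pg,\pi_pg')$ in a product of two projective spaces. Its part at infinity has dimension at most $b$. None of the linear systems has a base point where the columns $T$ of $g$ do not vanish, so the second inequality applies.

The $(n-6)\times6$ matrices of rank at most one form a cone of dimension $n-1$, and $6(n-6)-(n-1)=\rho$. So there is a linear map $J$, defined over $\QQ$, from $\CC^\rho$ to the $(n-6)\times6$ matrices, such that $J(z)$ has rank at least two for $z\ne0$. At any place, the tuple of $2\times2$ minors of $J(z)$ has absolute value $|z|^2$.

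Define recursively
\[
Z_B=J(\lambda_B^{M_B})+\alpha_B(g\,u_B)+\alpha'_B(g'u_B),
\]
where $u_B$ is the ordered product of the $h_{B'}(Z_{B'})$ over the blocks $B'$ before $B$. Here $\alpha_B,\alpha_B'$ are fresh affine linear functions of the columns outside $B$, and the first summand is omitted for single columns. Let $u$ be the ordered product of all the $h_B(Z_B)$. If the exponents are successively chosen large enough, then:
\begin{itemize}
\item[($**$)] If a form in $\lambda_B$ is large, then for every $\nu$ the columns $B$ of $g_\nu u_Bh_B(Z_B)$ are unbounded, even after any one row is deleted.
\end{itemize}
Otherwise, multiplication by $(g_\nu u_B)^{-1}$ shows that $J(\lambda_B^{M_B})$ is the sum of a matrix of rank at most one and a matrix of absolute value at most $R^c$, with $c$ independent of $M_B$. Since $\pi_pg$ and $\pi_pg'$ are finite, we have $|\lambda_B|^{M_B}>R^c$ for large $M_B$. The $2\times2$ minors then have absolute value at most $|\lambda_B|^{M_B}R^c<|\lambda_B|^{2M_B}$, a contradiction.

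\smallskip
\emph{Step 4: definition of $C$.} Consider the chain
\[
g\longrightarrow\dots\longrightarrow g\,u=g_0u\longrightarrow\dots\longrightarrow g_ru=g'u\longrightarrow\dots\longrightarrow g'.
\]
In the first part the factors of $u$ are attached one at a time, and in the last part they are removed. Each step changes only one block of columns or one row. The \emph{projection} of the step is the map on $W$ given by the remaining entries.

All these projections are finite. For rows and single columns this follows from the last assertion of ($*$) and from ($**$). For types I and II, the first $p$ columns of $g$ or $g'$ are still present. For type III, either the columns $T$ are unbounded, or by ($*$) and ($**$) a block of type I or II is unbounded.

Let $C$ be defined by the intersection of the conductors of these projections. As $g\equiv g'$ modulo $\tau$, each step is a multiplication by a matrix whose entries are congruent modulo $\tau$ to polynomials in its projection. Let $\iota$ be as in (i). After composition with $\iota$, every multiple of $\tau$ is such a polynomial as well. So each step is then induced by an automorphism of $\SL_n$. This proves (i).

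\smallskip
\emph{Step 5: counting conditions.} A point of $C\setminus D$ lies in a pair $\zeta$ that is contracted by the projection of some step, but not by $\Phi$ or $\Phi'$. Let $a_0$ be the finite set of terms of $a$ that we used. We claim that
\begin{equation}\label{eq.deficit}
\trdeg_{K(\zeta)}K(\zeta,a_0)\le\#a_0-(n-6)^2 .
\end{equation}

Consider the change of a block $B$ in either round, and assume that the columns outside $B$ do not contract $\zeta$ at that moment. Then affine linear functions of these columns restrict to arbitrary functions on $\zeta$. So the constancy of a new column on $\zeta$ imposes at least $n-6$ independent affine linear equations on the fresh coefficients of that column. If the column is first multiplied by $g_\nu g^{-1}$ and one entry is deleted, there are still at least $n-7$ equations. These equations are defined over the algebraic closure of the field generated by $K(\zeta)$ and the earlier coefficients. (On the side of $g$ we count $\alpha_B'$ as earlier than $\alpha_B$, and conversely for $g'$.) Hence the losses in transcendence degree add up over the columns.

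Suppose that $\zeta$ is contracted at a column step, say on the side of $g$, and let $B$ be the first block for which this happens. The columns outside $B$, at least $n-6$ in number, are then constant on $\zeta$. Look at the last previous change of such a column. The assumption of the preceding paragraph held at that change. In the second round this is due to the choice of $B$. In the first round, the whole matrix would otherwise contract $\zeta$, although it is equivalent to $\Phi$. This gives $(n-6)^2$ equations.

If $\zeta$ is contracted only at row steps, the assumption holds throughout the second round. We then get $n(n-7)\ge(n-6)^2$ equations. This proves \eqref{eq.deficit}.

For every field $K'\supseteq K$ over which $a$ is algebraically independent, \eqref{eq.deficit} yields
\[
0\le\trdeg_{K'(a)}K'(a,\zeta)\le\trdeg_{K'}K'(\zeta)-(n-6)^2 .
\]
The pairs in $W$ form a variety of dimension $2\dim W$, which gives (ii). Those that meet $Y$ form a variety of dimension at most $13n+b+1<(n-6)^2$, which gives (iii).
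\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.isotopy}]
We apply Lemma~\ref{lem.chain} once at each end of the family and patch the results. Let $F$ and $F'$ be defined over a finitely generated field $K$. Choose a vector $u\in\CC^m$, an $(n-14)\times14$ matrix $v$ and infinite sequences $a,a'$, such that all their entries together are algebraically independent over $K$.

On $\CC^m\times\CC$, with coordinates $(x,t)$, put $y=x-tu$. Let $A$ be the algebra generated by $\pi'F$, let $\mathfrak c$ be the conductor, and put $S=A\cap\CC[y]$. By (c), the generic projection $y$ embeds the conductor scheme. So $I=\mathfrak c\cap\CC[y]$ satisfies
\[
I\subseteq S,\qquad \CC[y]/I=\CC[x,t]/\mathfrak c,\qquad S/I=A/\mathfrak c .
\]
Hence $\CC[y]$ is finite over $S$, and $S$ is finitely generated.

Let $W=\CC^m\times\CC$, with coordinates $(x,\sigma)$. Consider the finite map
\[
\kappa\colon W\longrightarrow\CC^m\times\CC,\qquad\kappa(x,\sigma)=(x,3\sigma^2-2\sigma^3).
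\]
Then $(y,\sigma)$ are also coordinates on $W$. Let $\varpi\colon W\to\Spec S$ be the natural map. Its fibres have dimension one.

\smallskip
\emph{The end $t=1$.} Put $\hat F(y)=F_1(y+u)$ and
\[
\Phi_1=(F\kappa)\cdot E_{1n}(\sigma),\qquad\Phi_1'=\hat F(y)\cdot E_{1n}(\sigma).
\]
Both maps are finite over the first $n-14$ columns together with the last one. Write $F$ in the coordinates $(y,t)$, substitute $t=1-(2\sigma+1)t'$, and multiply by $E_{1n}(\sigma)$. The result is $\Phi_1'$ for $t'=0$ and $\Phi_1$ for $t'=(\sigma-1)^2$. So Lemma~\ref{lem.chain} applies with $\tau=\sigma-1$ and the sequence $a'$. It gives a subscheme $C_1$ defined over $K(u,a')$.

A pair contracted by $\Phi_1$ is mapped by $\kappa$ onto a pair contracted by $\pi_{n-1}F$. A pair contracted by $\Phi_1'$ is mapped by $y$ onto a pair contracted by $\pi_{n-1}\hat F$. By (d) and (ii), we get $\dim C_1\le13n-36$. Thus
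\[
Y=\varpi^{-1}\bigl(\overline{\varpi(C_1)}\bigr)
\]
has dimension less than $13n$, and it is defined over $K(u,a')$.

\smallskip
\emph{The end $t=0$.} Let $B$ consist of the last $14$ columns, and put
\[
\Phi_0=(F\kappa)\cdot h_B(\sigma v),\qquad\Phi_0'=(F'\kappa)\cdot h_B(\sigma v).
\]
Lemma~\ref{lem.chain} applies with $\tau=\sigma$, the sequence $a$, and
\[
\Gamma(x,\sigma,t')=F'(x,(3-2\sigma)t')\cdot F(x,(3-2\sigma)t')^{-1}\cdot\Phi_0(x,\sigma).
\]
It gives a subscheme $C_0$ defined over $K(v,a)$.

The map $\Phi_0'$ contracts no pair, by (a). Suppose that $\Phi_0$ contracts a pair $\zeta$ that meets $Y$. Then $\pi'F\kappa$ contracts $\zeta$. By (c), this map is finite and its differential has kernels of dimension at most two. So $\zeta$ lies in a family of dimension at most $\dim Y+1\le13n$ that is defined over $K(u,a')$. By (b), $\sigma$ is not constant on $\zeta$. The constancy of the last $14$ columns of $\Phi_0$ on $\zeta$ therefore determines $v$. This is impossible, since $v$ has $14(n-14)>13n$ algebraically independent entries. Now (iii) gives $C_0\cap Y=\varnothing$.

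\smallskip
\emph{Patching.} We claim that some $s\in S$ equals $0$ on the scheme $C_0$ and $1$ on the scheme $C_1$. If $Y$ is empty, take $s=0$. Otherwise $C_0\ne W$, so $\kappa(C_0)$ is a proper closed subset. It is defined over a field over which $u$ is generic, so the projection $y$ is finite on it. Hence $\varpi(C_0)$ is closed. It is disjoint from $\overline{\varpi(C_1)}$. The ideals of $C_0$ and $C_1$ therefore meet $S$ in comaximal ideals, and the claim follows.

Let $\iota\colon\CC^m\to W$ be the graph $\sigma=s(y)$. Then
\[
\hat F\sim\Phi_1'\iota\sim\Phi_1\iota\sim F\kappa\iota\sim\Phi_0\iota\sim\Phi_0'\iota\sim F'\kappa\iota .
\]
The second and fifth equivalences come from (i). The first, third and fourth hold because $s$ is a polynomial in $\pi'F$. The last holds because $\pi'F'\kappa\iota$ is an embedding. As $\kappa\iota$ is straight, $F'\kappa\iota$ is standard. Hence so are $\hat F$ and $F_1$.
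\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.unique}]
Every morphism $f\colon\CC^d\to\SL_n$ is joined to the constant map $1$ by a family $\gamma(x,t)=f(tx)c(t)$, where $c$ is a polynomial path from $f(0)^{-1}$ to $1$. So any two such morphisms are joined by a family.

Suppose first that $2d<(n-6)^2$. Apply Proposition~\ref{prop.finite} to each of two given embeddings, and then Lemma~\ref{lem.chain} with $\tau=1$. By (ii), $C$ is empty. By (i), the embeddings are equivalent.

From now on let $2d\ge(n-6)^2$, so that $d>114n$. By Lemma~\ref{lem.standard}, it suffices to show that a given embedding is standard. Apply to it the automorphism $\alpha$ of Lemma~\ref{lem.generic}, and then Proposition~\ref{prop.finite}. Call the result $f_1$, and let $\gamma$ join $1$ to $f_1$.

\smallskip
\emph{Step 1: a finite family.} We consider maps $\CC^d\times\CC\to\SL_n$ of the form
\[
P(x,t)=\Omega\bigl(t(1-t)Q(x)\bigr)\cdot\gamma(x,t)\cdot w(\psi(x,t)),
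\]
where $\Omega$ and $Q$ are as in Lemma~\ref{lem.perturb} and $\psi$ has values in $(\CC^{n-1})^p$. At a place put $R=|(x,t)|$. By Lemma~\ref{lem.standard}, there is an integer $c\ge2$, independent of $Q$ and $\psi$, such that $|\psi|<R^c$ whenever $\pi_pP$ is bounded. Put
\begin{align*}
\psi_0&=(x_1+x_2^c,\dots,x_{d-1}+x_d^c,\ x_d,\ x_1^c,\ 0,\dots,0),\\
\psi_1&=(\lambda_1(f_1)^M,\dots,\lambda_p(f_1)^M),
\end{align*}
with $\lambda_j$ as in Lemma~\ref{lem.forms}. For large $M$, both have absolute value at least $|x|^c$ whenever $|x|>1$. The map $\psi_0$ is straight. The map $f=f_1\cdot w(\psi_1)$ arises from $f_1$ by an automorphism defined over $\QQ$, namely by changing the columns $1,\dots,p$ in turn.

Let $c'$ bound the degrees of $\psi_0$ and $\psi_1$, and let $\Psi$ be a generic tuple of forms of degree $c+c'$ in $(x,t)$. Put
\[
\psi'=(1-t)\psi_0+t\psi_1,\qquad\psi=\psi'+t(1-t)\Psi .
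\]
Take a projective model on which $[1:x:t]$ and $[\psi']$ are morphisms. Its part at infinity has dimension $d<p(n-1)-1$. So at no point of this part does $\Psi$ lie in the line $[\psi']$. Hence at every place
\[
|\psi|=\max\bigl(|\psi'|,\ |t(1-t)|R^{c+c'}\bigr).
\]
Suppose that $|\psi|<R^c$. Then $|t|$ or $|1-t|$ is less than $R^{-c'}$. Thus $R=|x|$, and $\psi'$ differs from $\psi_0$ or $\psi_1$ by a bounded tuple. This gives $|\psi'|\ge R^c$, a contradiction. So $\pi_pP$ is finite for every $Q$, and
\[
P_0=w(\psi_0),\qquad P_1=f .
\]

\smallskip
\emph{Step 2: coordinates.} Let $\pi=\pi_{n-35}$ and $r(Z)=h_B(Z)$, where $B$ consists of the last $35$ columns. Let $\mathcal Z$ be the space of those $Z$ that are supported in the first $21$ columns of $B$. These are the columns of $B$ retained by $\pi'$. Choose distinct matrix units $\eta,v,v'$ in the first column of $B$. Let $H\subseteq\mathcal Z$ be spanned by the matrix units other than $v$ and $v'$, and put $e=d-\dim H$. As $\dim H=21(n-35)-2$ and $2d\le n^2+n-4$, we have
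\begin{equation}\label{eq.e}
e>72n\qquad\text{and}\qquad2e+1<n(n-35).
\end{equation}

By Lemma~\ref{lem.generic}, the tangent spaces of the conductor scheme $C$ of $\pi f$ have dimension less than $36n$. So a generic linear projection to $\CC^e$ embeds $C$, which makes $C$ a graph over its image. After a tame change of coordinates, we may therefore write $\CC^d=H\times\CC^e$, with coordinates $(h,y)$, so that
\[
C\subseteq\{h=\eta\}\quad\text{as schemes.}
\]

Let $\bar P(y,t)$ be the restriction of $P$ to $h=0$. Then $\pi\bar P_0$ and $\pi\bar P_1$ are embeddings. By Lemma~\ref{lem.perturb} and \eqref{eq.e}, a generic choice of $Q$ makes every $\pi\bar P_t$ an embedding. Thus $(\pi\bar P,t)$ is an embedding.

\smallskip
\emph{Step 3: the first application of Proposition~\ref{prop.isotopy}.} The image of $\pi\bar P$ is closed and consists of matrices of full rank. So $\pi\bar P$ has a left inverse $\Lambda$ whose entries are polynomials in $\pi\bar P$. Multiplying the last $35$ columns of $\bar P\cdot r(Z)$ by $\Lambda$ gives $Z+\Theta(y,t)$, for some polynomial matrix $\Theta$. Let $\theta$ be the entry of $\Theta$ in the position of $v'$, and put
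\[
F(y,h,z,t)=\bar P(y,t)\cdot r\bigl(h+zv+(t-\theta(y,t))v'\bigr),\qquad F'=F_0\cdot r(tv').
\]
From $\pi'F$ we recover polynomially first $t$, then $y$, and then $h$ and $z$. So $\pi'F$ is an embedding, which gives (b), (c) and (d) with $m=d+1$. The map $F'$ is $w$ composed with a straight map, and $\pi'F'$ is an embedding by Lemma~\ref{lem.standard}. Hence $F_1$ is standard. As $\theta(y,1)$ is a polynomial in $\pi f(0,y)$, the embedding
\begin{equation}\label{eq.cylinder}
(h,y,z)\longmapsto f(0,y)\cdot r(h+zv)
\end{equation}
is standard too. Its composition with $\pi'$ is an embedding.

\smallskip
\emph{Step 4: the second application.} Now let $m=d$, let $F'$ be the map \eqref{eq.cylinder} with $z=t$, and put
\[
F(h,y,t)=f(th,y)\cdot r\bigl((1-t)h+tv\bigr).
\]
Then $F_0=F_0'$, and (a) holds. The map $F$ is the composition of the embedding
\[
(h,y,t)\longmapsto\bigl((th,y),\,(1-t)h+tv\bigr)\in\CC^d\times\mathcal Z
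\]
with the map $(x,Z)\mapsto f(x)r(Z)$. As in Step~3, the algebra generated by $\pi'(f(x)r(Z))$ contains the entries of $\pi f(x)$ and of $Z+\Theta'(x)$, for some polynomial map $\Theta'\colon\CC^d\to\mathcal Z$. By Lemma~\ref{lem.generic}, $\pi'F$ is therefore finite with fibres of length at most two. Its conductor scheme embeds into $C\times\mathcal Z$, whose tangent spaces have dimension less than $57n<d/2$. This is (c).

Let $\zeta$ be a pair contracted by $\pi_{n-1}F$. The map $(th,y)$ sends it isomorphically onto a pair $\zeta'$ contracted by $\pi f$. So $\zeta'\subseteq C$, and $th=\eta$ on $\zeta$. Thus $t$ is invertible on $\zeta$, and there
\[
(1-t)h+tv=(t^{-1}-1)\eta+tv .
\]
If $t$ is constant on $\zeta$ and $F$ contracts $\zeta$, then $f$ contracts $\zeta'$, which is absurd. This is (b).

In general, the displayed matrix affects only column $n-34$. So $\zeta'$ is contracted by the projection of $f$ that omits the columns $n-34$ and $n$. By Lemma~\ref{lem.generic}, such pairs cover a set of dimension at most $2d-n(n-2)\le3n-4$. A point of $\zeta$ is determined by its image in $\zeta'$ and by $t$, so (d) follows.

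Hence $F_1=f\cdot r(v)$ is standard, and so is $f$.
\end{proof}

\section{Embeddings of $\CC^b$ into $\SL_n$}

\begin{theorem}\label{thm.sharp}
For $n\ge8$ there is an embedding $\CC^b\to\SL_n$ that does not extend to a finite morphism $\CC^b\times\CC\to\SL_n$. In particular, it is not equivalent to a standard embedding.
\end{theorem}

The second sentence follows from the first, since $b<n(n-1)$.

For a smooth variety $Y$, let $H^i(Y)$ be the cohomology of the Gersten complex of Witt groups. All smooth varieties below have trivial canonical bundle. We use the following facts, see \cite{Fa1,Fa2}.
\begin{itemize}
\item Pull-back along an affine bundle is an isomorphism. In particular, $H^0(\CC^m)=\mathbb Z/2$ via the rank, and $H^i(\CC^m)=0$ for $i>0$.
\item A finite morphism $g\colon X\to Y$ of smooth varieties with volume forms induces $g_*\colon H^i(X)\to H^{i+c}(Y)$, where $c=\dim Y-\dim X$. This map depends on the forms only up to squares of units. It is functorial, and it is compatible with exterior products and transversal base change.
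\item If $g$ is an embedding, there is an exact sequence
\[
\cdots\to H^{i-c}(X)\to H^i(Y)\to H^i(Y\setminus X)\to H^{i-c+1}(X)\to\cdots .
\]
\end{itemize}
Put $[g]=g_*\langle1\rangle$. On $\CC^m$ and on $\SL_n$ the volume form is unique up to a constant, so the choice of form is irrelevant there. If $g\colon\CC^b\to\SL_n$ extends to a finite morphism on $\CC^b\times\CC$, then $[g]=0$, because $H^1(\CC^{b+1})=0$.

Let $B_n\subseteq\SL_n$ be the group of upper triangular matrices. A volume form on $B_n$ is unique up to a constant and a character. It is an eigenvector for the left and the right translations by the diagonal torus. The two weights differ, up to sign, by the sum of the positive roots, which is a square in the character group. Call the form \emph{even} if the weights are squares. This can be tested on each simple coroot, from either side. Even forms are unique up to squares. We use them to define
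\[
[B_n]\in H^{c_n}(\SL_n),\qquad c_n=n(n-1)/2 .
\]
On $B_2$ the form $dx_{11}\wedge dx_{12}$ is even. It is $x_{11}$ times the form induced by the equation $x_{21}=0$. So, relative to this equation, $[B_2]$ is represented by $\langle x_{11}\rangle$ on $B_2$.

\begin{lemma}\label{lem.borel}
We have $[B_n]\ne0$, and $H^i(\SL_n)=0$ for $i>c_n$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=1$ being clear. Let $c=c_{n-1}$. Let $V_j\subseteq\SL_n$ be the set of matrices whose first column lies in the span of $e_1,\dots,e_j$. The map
\[
\SL_2\times\CC^{n-2}\times\SL_{n-1}\longrightarrow V_2,\quad
(A,z,X)\longmapsto\begin{pmatrix}A&0\\0&1\end{pmatrix}\prod_{j\ge3}E_{1j}(z_j)\begin{pmatrix}1&0\\0&X\end{pmatrix}
\]
is an isomorphism. It identifies $B_2\times\CC^{n-2}\times B_{n-1}$ with $B_n$. The product of even forms is even: test the first simple coroot from the left and the others from the right.

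The first column makes $\SL_2$ an affine bundle over $\CC^2\setminus\{0\}$. Apply the exact sequence to $\{0\}\times\SL_{n-1}\subseteq\CC^2\times\SL_{n-1}$. It shows that $H^i(V_2)=0$ for $i>c+1$, and that the boundary map $H^{c+1}(V_2)\to H^c(\SL_{n-1})$ is an isomorphism. This map sends the class of $B_n$ to $[B_{n-1}]\ne0$, because $\langle x_{11}\rangle$ has residue $\langle1\rangle$ at $x_{11}=0$.

For $j\ge3$, the variety $V_j\setminus V_{j-1}$ is the product of $\CC^*\times\SL_{n-1}$ with an affine space. By the exact sequence for $\{0\}\subseteq\CC$, its cohomology vanishes in degrees above $c$. Hence $H^{i-1}(V_{j-1})\to H^i(V_j)$ is an isomorphism for $i\ge c+2$. As $V_n=\SL_n$ and $c_n=c+n-1$, the lemma follows.
\end{proof}

Let $n\ge8$, and let $H\subseteq\SL_n$ be the vector group generated by the $E_{ij}$ with $i\le3$ and $j\ge6$. Its dimension is $k=3(n-5)\ge n$.

\begin{lemma}\label{lem.cohn}
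There is a finite morphism $g_0\colon\CC^{b-k}\times H\to\SL_n$ with $g_0(x,h)=g_0(x,1)h$ and $[g_0]=[B_n]$.
\end{lemma}

\begin{proof}
Cohn's matrix
\[
\chi(x,y)=\begin{pmatrix}1+xy&x^2\\-y^2&1-xy\end{pmatrix}
\]
identifies $\CC^2/\pm1$ with the surface $\{u=0\}\subseteq\SL_2$, where $u=x_{11}+x_{22}-2$. The form $dx\wedge dy$ descends, up to a constant, to the form induced by the equation $u$. So $[\chi]$ is represented by the trace form of the double cover, which is $\langle1,x_{21}\rangle$ on this surface. The boundary of $\langle u,ux_{21}\rangle$ in the Gersten complex is the sum of this cycle and the form $\langle u\rangle$ on $B_2$. On $B_2$ we have $u=(x_{11}-1)^2/x_{11}$. As $-1$ is a square, signs do not matter, and we get $[\chi]=[B_2]$.

Consider the copies of $\SL_2$ acting on the coordinates $i,i+1$. Let $L_o$ be their product over odd $i$, and $L_e$ their product over even $i$. Put $P_o=L_oB_n$ and $B_o=L_o\cap B_n$, and define $P_e$ and $B_e$ likewise. Let $U'$ be the group of upper unitriangular matrices with zero superdiagonal. Multiplication gives an isomorphism $B_o\times U'\times L_e\to P_e$. Hence
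\[
L_o\times U'\times L_e\cong L_o\times^{B_o}P_e=P_o\times^{B_n}P_e .
\]
As $P_o/B_n$ is projective, the multiplication map $L_o\times U'\times L_e\to\SL_n$ is proper, and thus finite. It identifies $B_o\times U'\times B_e$ with $B_n$. The product of even forms is again even: test the odd coroots from the left and the even ones from the right.

Insert $\chi$ into each of the $n-1$ factors $\SL_2$. This gives a finite morphism from an affine space of dimension $b$, whose class is $[B_n]$. The group $H\subseteq U'$ is normalized by $L_e$, and $U'$ is the product of an affine space with $H$ as a right $H$-variety. Moving the factor $H$ to the right of $L_e$ is a change of coordinates that brings the morphism into the required form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.sharp}]
Let $\Omega$ and $Q$ be as in Lemma~\ref{lem.perturb}. For odd $M$ put
\[
G_t(x,h)=\Omega(tQ(x))\cdot g_0(x^M,h).
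\]
For large $M$ and every $Q$, the map $(x,h,t)\mapsto(G_t(x,h),t)$ is finite. Indeed, consider a place at which $t$ and $G_t$ are bounded. Then $|g_0(x^M,h)|\le\max(1,|x|)^{c}$. Since $g_0$ is finite, this gives $|(x^M,h)|\le\max(1,|x|)^{c'}$. Here $c$ and $c'$ do not depend on $M$ or $Q$. For $M>c'$ it follows that $x$ and $h$ are bounded, which is impossible.

By base change and homotopy invariance, $[G_1]=[G_0]$. The map $x\mapsto x^M$ has odd degree, so $[G_0]=[g_0]$. By Lemmas~\ref{lem.borel} and~\ref{lem.cohn}, $[G_1]\ne0$. Thus $G_1$ does not extend to a finite morphism on $\CC^b\times\CC$.

Finally, $k\ge n$ gives $2(b-k)<\dim\SL_n/H$. By Lemma~\ref{lem.perturb}, for generic $Q$ the map $x\mapsto G_1(x,1)H$ to $\SL_n/H$ contracts no pair. Then $G_1$ contracts no pair either. Being finite, it is an embedding.
\end{proof}

\end{document}
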